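\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathpazo,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ph}{\mathbf{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{\textbf{On exhaustive search for 2-clustering:\\ Euclidean 2-center and polynomial objectives}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean 2-center problem asks for the least radius at which two balls cover $n$ given points in $\R^d$. Trying all bipartitions solves it in about $2^n$ steps. Aman, Karthik C.~S.\ and Punna [ESA'24] solved the related 2-means problem in about $1.73^n$ steps, and asked whether 2-center also admits an exponential speedup. We prove the following.
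\begin{itemize}
\item A $2^{(1-\eps)n}$ time algorithm for Euclidean 2-center would decide CNF formulas with $n^{1.99}$ clauses of unrestricted width in time $2^{(1-\eps)n+o(n)}$. This gives a conditional negative answer. Under the same assumption, the base $2$ is optimal for Euclidean $k$-center for every fixed $k\ge2$.
\item Unconditionally, every objective of bounded degree admits an exponential speedup. For each fixed $q$, a polynomial of degree $q$ with arbitrarily large integer coefficients can be minimized over $\{0,1\}^n$ in randomized time $2^{(1-\eps_q)n}$, up to factors polynomial in the input length. This covers higher-power versions of 2-means, higher-order 2-min-sum, and Max-$q$-SAT with arbitrary weights. The algorithm uses no fast matrix multiplication.
\end{itemize}
\end{abstract}

\section{Introduction}

In the Euclidean $k$-center problem, we must place $k$ centers anywhere in $\R^d$ so that the largest distance from one of $n$ input points to its nearest center is as small as possible. Together with $k$-means and $k$-median, it is one of the three standard center-based models of clustering.

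When the dimension is unbounded, the problem is NP-hard already for $k=2$~\cite{Meg90}, although it has an approximation scheme for every fixed $k$~\cite{BHI02}. In fixed dimension it can be solved in time $n^{O(k^{1-1/d})}$~\cite{AP02}, and conditional lower bounds for that regime appear in~\cite{BBC26}. Our concern is exact algorithms in high dimension.

\paragraph{Fine-Grained Complexity.}
A 2-clustering problem on $n$ points has about $2^n$ candidate solutions. For 2-means, Aman, Karthik C.~S.\ and Punna~\cite{AKP24} brought the running time down to $1.7297^n\cdot\poly(n,d)$, for integer coordinates of moderate size. They used the fact that, once the cluster sizes are fixed, the 2-means cost is a quadratic polynomial in the indicator vector of a cluster. Williams's algorithm for binary constraints~\cite{Wil05} then applies. They left the corresponding question for 2-center and 2-median open.\footnote{If the centers must be input points, then $k$-center and $k$-median can be solved in $1.89^n\cdot\poly(n)$ time~\cite{FGI22}. That argument does not apply to centers chosen from all of $\R^d$.}
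\begin{center}
\textit{Does Euclidean 2-center need time $2^{n-o(n)}$?}
\end{center}
We show that it does, unless satisfiability of formulas with almost quadratically many clauses can be sped up by the same amount.

\begin{theorem}\label{thm:lower}
Suppose that, for some $\eps\in(0,1)$, Euclidean 2-center on $n$ points of $\{-M,\dots,M\}^d$ can be solved in time $2^{(1-\eps)n}\cdot\poly(n,d,M)$. Then, for every fixed $\zeta>0$, each of the following problems on $n$ Boolean variables can be solved in time $2^{(1-\eps)n+o(n)}$:
\begin{itemize}
\item[(i)] satisfiability of CNF formulas with at most $n^{2-\zeta}$ clauses, of any width;
\item[(ii)] maximizing the number of satisfied constraints among $m$ symmetric constraints of arity at most $w$, whenever $mw^{11}\le n^{2-\zeta}$.
\end{itemize}
\end{theorem}

The algorithm in the hypothesis may be pseudo-polynomial in the coordinates, as the 2-means algorithm of~\cite{AKP24} is. The theorem therefore compares the two objectives on the same kind of input.

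The Strong Exponential Time Hypothesis implies that (i) has no such algorithm. However, recent manuscripts claim subexponential algorithms for formulas of bounded width (see~\cite{Ant26} and the account in~\cite[Section~1.1]{Kut26}), so we do not rely on that hypothesis. Theorem~\ref{thm:lower} is useful as long as (i) or (ii) is hard, and both allow unbounded arity and polynomial density. For $m$ clauses the classical bound is $2^{n-n/O(\log(m/n))}$~\cite{Sch05,CIP06}. We know of no $(2-\eps)^n$ algorithm for (i), or for (ii) with, say, $n^{1.4}$ majority constraints of arity $n^{0.05}$.

The reduction uses the fact that the radius of a cluster depends on its members through terms of unbounded degree. This suggests a second question.
\begin{center}
\textit{Can exhaustive search be beaten for every objective of bounded degree, at any precision?}
\end{center}

\begin{theorem}\label{thm:upper}
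For every fixed $q$ there is an $\eps_q>0$ and a randomized algorithm with the following guarantee. Given a polynomial of degree at most $q$ in $n$ variables with $L$-bit integer coefficients, it finds a minimizer in $\{0,1\}^n$ with probability at least $1-2^{-n}$, in time $2^{(1-\eps_q)n}\cdot\poly(n,L)$.
\end{theorem}

For small weights such speedups were found very recently, through hyperclique detection: by Chan, Itakura, Ma and Yu~\cite{CIMY26} for Max-3-SAT, and by Alman, Li, Pant, Pratt and Williams~\cite[Theorem~4]{ALP26} for constraints of any fixed degree. The latter bound is polynomial in the number of unweighted constraints, so it is pseudo-polynomial in the weights. For $q=2$, large weights can be handled by combining~\cite{Wil05} with the Exact Triangle algorithm of Alman and Vassilevska Williams~\cite{AV26}. For $q\ge3$ and arbitrary weights, the best earlier bound we know is $2^{n-n^{\Omega(1/q)}}$~\cite{BKK19}. Our constants $\eps_q$ are very small.

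\paragraph{Connection to Satisfiability.}
The proof of Theorem~\ref{thm:lower} has two parts.
\begin{itemize}
\item[(i)] We build point sets in which the two clusters see the metrics of a matrix $Q$ and of its inverse. The costs of a set and of its complement then add up to a constant. Bounding both costs from above therefore tests an \emph{equality}, to very high precision. If $Q-I$ has rank $s$, only $4s+2$ auxiliary points are needed.
\item[(ii)] We choose $Q$ so that the digits of the cost reveal the number of violated clauses. About $\sqrt m$ groups of clauses share one matrix of rank about $\sqrt m$, by Chinese remaindering. The idea of packing coordinates in this way, and then guessing the packed value, comes from the dimension reductions for Orthogonal Vectors of Williams~\cite{Wil18} and Chen~\cite{Che18}.
\end{itemize}

\paragraph{Connection to the Polynomial Method.}
For Theorem~\ref{thm:upper}, we approximate the phase $\exp(2\pi iP(x))$ of a bounded-degree polynomial $P$ by a random polynomial with few monomials. A product of $n$ random unit complex numbers is usually close to a combination of products of a small fraction of them. Each use of this fact lowers the degree of $P$ by one. Only phases occur, so the size of the coefficients is irrelevant.

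Using concentration to obtain low-degree probabilistic polynomials goes back to Alman and Williams~\cite{AW15}; see also~\cite{ACW16}. The last step of our algorithm sums over a small block of variables and evaluates the result everywhere, as in~\cite{LPT17}.

\medskip
Two questions of~\cite{AKP24} are not settled here.
\begin{center}
\textit{Is there a $2^{(1-\eps)n}$ time algorithm for Euclidean 2-median, or for $k$-means with $k\ge3$?}
\end{center}

\paragraph{Organization of the Paper.}
Section~\ref{sec:prelim} defines the problems. Section~\ref{sec:geom} reduces an algebraic problem, Moment Listing, to 2-center. Section~\ref{sec:sat} reduces satisfiability to Moment Listing and proves Theorem~\ref{thm:lower}. Section~\ref{sec:algo} proves Theorem~\ref{thm:upper}, and Section~\ref{sec:cons} draws the consequences for other clustering objectives.

\section{Preliminaries}\label{sec:prelim}

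We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. For $T\subseteq[\nu]$, the vector $g_T$ and the matrix $U_T$ keep the rows indexed by $T$, and $Q[T]$ is the principal submatrix of $Q$ on $T$. The complement of $T$ is $\overline T$.

\subsection{Problem Definitions}

\paragraph{Euclidean $k$-center problem.}
Given $n$ points in $\Z^d$ and a rational number $r$, decide whether the points can be covered by $k$ closed balls of radius $r$.

\paragraph{Symmetric constraints.}
A constraint of arity $w$ consists of $w$ literals on distinct variables and a Boolean function of them. It is \emph{symmetric} if its value depends only on the number of true literals. Clauses, parities and majorities are examples.

\paragraph{Sums of products.}
A \emph{sum of products} with parameters $(m,w,A)$ is a function $\Phi:\{0,1\}^n\to\Z$ given as a sum of $m$ products of $w$ factors each. Each factor is a constant $\alpha$ or has the form $\alpha+\beta x_i$, with integers $|\alpha|,|\beta|\le A$. No variable occurs twice in one product.

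\paragraph{Moment Listing problem.}
For $g\in\Z^\nu$, $U\in\Z^{\nu\times s}$ and $T\subseteq[\nu]$, define the \emph{moments}
\[
c_t(g,U;T):=g_T^\top\,(U_TU_T^\top)^t\,g_T,\qquad t=0,1,2,\dots
\]
They are nonnegative integers, equal to $0$ when $T$ is empty. The input to Moment Listing is an integer $w\ge1$ and a pair $g,U$ with entries in $\{1,\dots,N\}$, where $s\ge1$. The output is the set of all tuples $\big(c_t(g,U;T)\big)_{0\le t<w}$, as $T$ ranges over the subsets of $[\nu]$.

\subsection{Standard Tools}

\paragraph{Hoeffding's inequality.}
If $X_1,\dots,X_n$ are independent and each lies in an interval of length $a$, then $\Pr\big[|\sum_i(X_i-\E X_i)|\ge t\big]\le2\exp(-2t^2/(na^2))$.

\paragraph{Fast evaluation.}
From the coefficients of a multilinear polynomial in $n$ variables, all its values on $\{0,1\}^n$ can be computed with $n2^{n-1}$ additions (Yates's algorithm; see~\cite{BHK09}).

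\section{Reduction from Moment Listing to 2-center}\label{sec:geom}

This section contains all of the geometry.

\begin{theorem}\label{thm:geom}
Let $Z:=4\nu sN^2$. An instance of Moment Listing can be solved by deciding $Z^{O(w^2)}$ instances of 2-center. Each has $\nu+4s+2$ points in $\Z^{\nu+s+1}$, with coordinates of absolute value $Z^{O(w^2)}$. The additional time is $Z^{O(w^2)}$.
\end{theorem}

Write $c_t(T)$ for $c_t(g,U;T)$. Since $\|g\|^2\le Z$ and $\|UU^\top\|\le Z$, we have $0\le c_t(T)\le Z^{t+1}$. Put
\[
B:=100Z^{w+1},\qquad \delta:=\frac{B^{1-w}}{50},\qquad \kappa(T):=\sum_{t=0}^{w-1}(-1)^tc_t(T)B^{w-1-t}.
\]
The moments in this sum lie in $[0,B)$. They can therefore be recovered from the integer $\kappa(T)$, last one first, by reduction modulo $B$. So it suffices to list the values of $\kappa$.

Let $V:=U/\sqrt B$ and $Q:=I+VV^\top$, and set $\Psi:=g^\top Q^{-1}g\le Z$. The two clusters will use the data
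\[
(Q_1,g^1):=(Q,\,g)\qquad\text{and}\qquad(Q_2,g^2):=(Q^{-1},\,Q^{-1}g).
\]
For $j\in\{1,2\}$ and $T\subseteq[\nu]$, define
\[
\psi_j(T):=\min\big\{z^\top Q_j^{-1}z\;:\;z\in\R^\nu,\ z_i\ge g^j_i\text{ for all }i\in T\big\}.
\]

\begin{claim}\label{claim:dual}
All entries of $g^1$ and $g^2$ are at least $1/2$. For every $T\subseteq[\nu]$,
\[
\psi_1(T)+\psi_2(\overline T)=\Psi\qquad\text{and}\qquad\big|\psi_1(T)-B^{1-w}\kappa(T)\big|\le\delta.
\]
\end{claim}

\begin{proof}
Let $\eta:=Z/B\le1/(100Z)$. The matrices $Q_j$, their principal submatrices and the inverses of these all have their eigenvalues in $[(1+\eta)^{-1},1+\eta]$. Each of them is thus within $\eta$ of the identity. Let $\mu:=Q_j[T]^{-1}g^j_T$. Then both $\|g^j-g\|$ and $\|\mu-g_T\|$ are at most $3\eta\|g\|<1/2$. The entries of $g$ are at least $1$, so those of $g^j$ and $\mu$ are at least $1/2$.

Extend $\mu$ by zeros outside $T$. The vector $z=Q_j\mu$ is feasible and has value $\mu^\top Q_j\mu$. For any feasible $z$, the nonnegativity of $\mu$ and Cauchy--Schwarz give
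\[
\mu^\top Q_j\mu=\ip{\mu}{g^j}\le\ip{\mu}{z}\le(\mu^\top Q_j\mu)^{1/2}\,(z^\top Q_j^{-1}z)^{1/2}.
\]
Consequently,
\begin{equation}\label{eq:psi}
\psi_j(T)=(g^j_T)^\top Q_j[T]^{-1}g^j_T.
\end{equation}

Let $y:=Q^{-1/2}g$. The columns of $Q^{1/2}$ indexed by $T$ have Gram matrix $Q_1[T]$, and their inner products with $y$ form $g^1_T$. By~\eqref{eq:psi}, $\psi_1(T)$ is the squared length of the projection of $y$ onto their span. In the same way, $\psi_2(\overline T)$ is the squared length of the projection of $y$ onto the span of the columns of $Q^{-1/2}$ indexed by $\overline T$. The two spans are orthogonal complements, so the two numbers add up to $\|y\|^2=\Psi$.

Finally, expanding $(I+U_TU_T^\top/B)^{-1}$ in~\eqref{eq:psi} gives $\psi_1(T)=\sum_{t\ge0}(-1)^tc_t(T)B^{-t}$. The terms with $t\ge w$ have total absolute value at most $2Z^{w+1}B^{-w}=\delta$.
\end{proof}

By the claim, $B^{1-w}\kappa(T)$ always lies in $[-\delta,\Psi+\delta]$. There are $Z^{O(w^2)}$ integers $a$ for which $\tau:=B^{1-w}a$ lies in this interval. For each of them we build a 2-center instance that tests whether $a$ is a value of $\kappa$.

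\paragraph{Construction.}
Let $C:=\big(I+(I+V^\top V)^{-1}\big)^{1/2}V^\top$, an $s\times\nu$ matrix. Since $Q^{-1}=I-V(I+V^\top V)^{-1}V^\top$, we have $C^\top C=Q-Q^{-1}$. Define linear maps $A_1,A_2:\R^\nu\to\R^{\nu+s}$ and vectors $h_1,\dots,h_\nu\in\R^{\nu+s}$ by
\[
A_1z:=(Q^{-1/2}z,\,0),\qquad A_2z:=(Q^{-1/2}z,\,Cz),\qquad h_i:=(Q^{1/2}e_i,\,0).
\]
For $j\in\{1,2\}$ they satisfy
\begin{equation}\label{eq:maps}
\|A_jz\|^2=z^\top Q_j^{-1}z,\qquad\ip{h_i}{A_jz}=z_i,\qquad1\le\|h_i\|\le3/2.
\end{equation}
Let $\hat h_i:=h_i/\|h_i\|$ and $o_j:=-A_jg^j$, so that $\|o_j\|^2=\Psi$. Let $f_{j,1},\dots,f_{j,s}$ be an orthonormal basis of the orthogonal complement of the range of $A_j$. Set $\sigma_1:=1$, $\sigma_2:=-1$, and
\[
\rho_1:=\tau+2\delta,\quad\rho_2:=\Psi-\tau+2\delta,\quad\xi:=\frac{\delta}{3Z},\quad R:=\frac{10sZ}{\xi},\quad R_j:=\sqrt{25R^2-\rho_j}.
\]
Note that $\rho_j>0$, that $\rho_j+2\delta\le2Z$, and that $R_j\ge4.9R$. The instance lies in $\R^{\nu+s}\times\R$ and has three kinds of points:
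\begin{itemize}
\item the \emph{main points} $p_i:=(4R\hat h_i,\ 0)$, for $i\in[\nu]$;
\item the \emph{anchors} of side $j$, namely $(o_j\pm R_jf_{j,l},\ 3\sigma_jR)$ for $l\in[s]$;
\item the \emph{guard} of side $j$, namely $(o_j,\ \sigma_j(3R+R_j))$.
\end{itemize}
We analyze these real points first and round them afterwards.

Consider a center $(y,\ \sigma_j(3R+u))$, where $y=o_j+v$. Its squared distances to the points, minus $25R^2$, are
\begin{align}
&\|v\|^2+u^2\mp2R_j\ip{f_{j,l}}{v}-\rho_j&&\text{for the anchors of side }j,\label{eq:anchor}\\
&\|v\|^2+u^2-2R_ju-\rho_j&&\text{for the guard of side }j,\label{eq:guard}\\
&\|y\|^2+u^2+6Ru-8R\ip{\hat h_i}{y}&&\text{for }p_i.\label{eq:main}
\end{align}

\paragraph{Completeness.}
Suppose that $\kappa(T)=a$. We show that two balls of radius $5R$ cover the points. Put $T_1:=T$ and $T_2:=\overline T$. Claim~\ref{claim:dual} gives $\psi_j(T_j)\le\rho_j-\delta$ for both $j$.

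Let $z$ attain $\psi_j(T_j)$, and choose the $j$-th center by $v:=(1+\xi)A_jz$ and $u:=0$. Then $\|v\|^2\le\psi_j(T_j)+3\xi Z\le\rho_j$, and $v$ is orthogonal to every $f_{j,l}$. So~\eqref{eq:anchor} and~\eqref{eq:guard} are at most $0$.

For $i\in T_j$ we have $\ip{h_i}{y}=(1+\xi)z_i-g^j_i\ge\xi/2$, and hence $\ip{\hat h_i}{y}\ge\xi/3$. Also $\|y\|^2\le(\sqrt Z+\sqrt{2Z})^2\le6Z$. Thus~\eqref{eq:main} is at most $6Z-8R\xi/3<0$, and the $j$-th ball contains $p_i$.

\paragraph{Soundness.}
Suppose that two balls of squared radius $25R^2+2\delta$ cover the points. We show that $\kappa(T)=a$ for some $T$.

The balls have diameter less than $10.1R$. In the last coordinate, each guard differs by at least $10.9R$ from the guard and the anchors of the other side. So we can number the balls such that ball $j$ contains the guard and all the anchors of side $j$. Partition $[\nu]$ into $T_1$ and $T_2$ so that ball $j$ contains $p_i$ for all $i\in T_j$.

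Fix $j$ and write the center of ball $j$ as above. The expressions~\eqref{eq:anchor}, for both signs, and~\eqref{eq:guard} are at most $2\delta$. Therefore
\[
\|v\|^2\le\rho_j+2\delta,\qquad|\ip{f_{j,l}}{v}|\le\frac{Z}{4R},\qquad u\ge-\frac{Z}{4R}.
\]
For $i\in T_j$, the expression~\eqref{eq:main} is also at most $2\delta$. This gives $8R\ip{\hat h_i}{y}\ge6Ru-2\delta\ge-2Z$.

Let $A_jz$ be the orthogonal projection of $v$ onto the range of $A_j$. It is within $sZ/(4R)$ of $v$. By~\eqref{eq:maps}, every $i\in T_j$ satisfies
\[
z_i-g^j_i=\ip{h_i}{o_j+A_jz}\ \ge\ -\frac32\cdot\frac{(s+1)Z}{4R}\ \ge\ -\frac{\xi}{10}\ \ge\ -\xi g^j_i.
\]
So $z/(1-\xi)$ is feasible in the definition of $\psi_j(T_j)$, and
\[
\psi_j(T_j)\le\frac{\|v\|^2}{(1-\xi)^2}\le(1+3\xi)(\rho_j+2\delta)\le\rho_j+4\delta.
\]
For $j=1$ this says $\psi_1(T_1)\le\tau+6\delta$. For $j=2$ it says, by Claim~\ref{claim:dual}, that $\psi_1(T_1)\ge\tau-6\delta$. A second use of the claim gives $|\kappa(T_1)-a|\le7\delta B^{w-1}<1$. Both numbers are integers, so they are equal.

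\paragraph{Rounding.}
The radii $5R$ and $\sqrt{25R^2+2\delta}$ differ by at least $\delta/(6R)$. Move each point by at most $\delta/(20R)$ to a common grid, and ask about the radius $5R+\delta/(20R)$. The answer is YES exactly when $a$ is a value of $\kappa$. After rescaling, the coordinates are integers of absolute value $Z^{O(w^2)}$.

The rounded points can be computed in time polynomial in their bit length. Indeed, we only take inverses and square roots of matrices with eigenvalues in $[1,2]$. We may choose $f_{1,l}:=(0,e_l)$, and obtain the $f_{2,l}$ by orthonormalizing the nearly orthonormal vectors $(-Q^{1/2}C^\top e_l,\ e_l)$. This proves Theorem~\ref{thm:geom}.\qed

\section{Reduction from Satisfiability to Moment Listing}\label{sec:sat}

We first treat an arbitrary sum of products.

\begin{theorem}\label{thm:sp}
Let $\Phi$ be a sum of products on $n$ variables with parameters $(m,w,A)$, and let $\ell:=w^4\sqrt m\,\log(2Amwn)$. The set of values of $\Phi$ on $\{0,1\}^n$ can be listed by deciding $2^{O(\ell)}$ instances of 2-center, with $2^{O(\ell)}$ additional time. In each instance, the number of points and the dimension are at most $n+O(w\sqrt m)$, and the coordinates have absolute value $2^{O(\ell)}$.
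\end{theorem}

\paragraph{Construction.}
Let $\Delta:=\lceil\sqrt m\,\rceil$. At most $w\Delta$ variables occur in more than $\Delta$ products. We try every assignment to these variables separately. Their factors become constants of absolute value at most $2A$.

Each product now shares a variable with fewer than $w\Delta$ others. Greedy coloring splits the products into at most $w\Delta$ classes, each consisting of products on disjoint sets of variables. Cut the classes into \emph{groups} of at most $\Delta$ products. The number of groups is $b\le w\Delta+m/\Delta\le2w\Delta$. Let $\Phi_G$ be the sum of the products in group $G$.

All matrices below have the same rows and columns. There is one row for each remaining variable, and one \emph{constant row} for each pair $(c,t)\in[\Delta]\times[w]$. The columns are the pairs $(c,t)\in[\Delta]\times\{0,\dots,w\}$. Thus $\nu\le n+w\Delta$ and $s=(w+1)\Delta$. For an assignment $x$, let $T(x)$ consist of all constant rows and the rows of the variables set to $1$.

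Fix a group $G$ and number its products $c=1,\dots,|G|$. Let the $t$-th factor of product $c$ be $\alpha+\beta x_i$, or just $\alpha$. In the matrix $U^G$, the constant row $(c,t)$ is $e_{c,t-1}+\alpha e_{c,t}$. If the factor has a variable $x_i$, then the row of $x_i$ is $e_{c,t-1}+\beta e_{c,t}$. All other rows are zero. This is well defined because a variable occurs at most once in $G$. Put
\[
v_0:=\sum_{c}e_{c,0},\qquad v_1:=\sum_ce_{c,w},\qquad g^{G,\pm}:=U^G(v_0\pm v_1).
\]

\begin{claim}\label{claim:walk}
For every assignment $x$,
\[
c_{w-1}\big(g^{G,+},U^G;T(x)\big)-c_{w-1}\big(g^{G,-},U^G;T(x)\big)=4\,\Phi_G(x).
\]
\end{claim}

\begin{proof}
Let $X:=(U^G_{T(x)})^\top U^G_{T(x)}$. The two moments equal $(v_0\pm v_1)^\top X^w(v_0\pm v_1)$, so their difference is $4v_0^\top X^wv_1$. The entry of $X$ at $\big((c,t),(c',t')\big)$ vanishes unless $c=c'\le|G|$ and $|t-t'|\le1$. Its entry at $\big((c,t-1),(c,t)\big)$ is the value of the $t$-th factor of product $c$. A walk of length $w$ from $(c,0)$ to $(c,w)$ has to advance at every step. Hence $v_0^\top X^wv_1$ is the sum of the products in $G$.
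\end{proof}

We have $\|X\|\le\operatorname{tr}X\le10w\Delta A^2$. So both moments in the claim lie between $0$ and $W:=2\Delta(10w\Delta A^2)^w$.

To the $2b$ pairs $(g^{G,\pm},U^G)$ we add one more pair $(g^0,0)$, where $g^0$ is the indicator vector of the constant rows. The moment $c_0(g^0,0;T)$ counts the constant rows in $T$, and it also lies in $[0,W]$.

Assign the first $2b+1$ primes to these pairs. The \emph{modulus} of a pair is the least power of its prime that exceeds $W$. Let $N$ be the product of the moduli. By the Chinese remainder theorem, applied to each entry, there is one pair $(g,U)$ with entries in $\{1,\dots,N\}$ that is congruent to every one of the $2b+1$ pairs modulo its modulus. We solve Moment Listing on $(g,U,w)$.

\paragraph{Completeness and Soundness.}
For fixed $T$ and $t$, the moment $c_t$ is an integer polynomial in the entries of the vector and the matrix. So $c_t(g,U;T)$ is congruent, modulo each modulus, to the moment of the corresponding pair.

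From a listed tuple we can therefore read off the number of constant rows in $T$. We keep the tuple if this number is $w\Delta$, that is, if $T=T(x)$ for an assignment $x$. For such a tuple, the residues of $c_{w-1}$ give the moments in Claim~\ref{claim:walk} exactly, and these give $\Phi(x)=\sum_G\Phi_G(x)$. Every assignment yields a kept tuple, and every kept tuple comes from an assignment. So we obtain exactly the values of $\Phi$.

Finally, $\log N=O(w^2\sqrt m\log(2Amw))$, so $Z^{O(w^2)}=2^{O(\ell)}$ in Theorem~\ref{thm:geom}. The $2^{w\Delta}$ assignments tried at the start are absorbed in this bound. This proves Theorem~\ref{thm:sp}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Theorem~\ref{thm:sp}, the assumed algorithm lists the values of a sum of products on $n'\le n$ variables in time $2^{(1-\eps)n'+O(\ell)}$. If that algorithm is randomized, we first reduce its error by repetition.

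(i) We use Schuler's width reduction~\cite{Sch05}. Let the formula have $m$ clauses, none of which repeats a variable, and let $w:=\lceil\log^2n\rceil$. While some clause has more than $w$ literals, branch in two ways: replace the clause by its first $w$ literals, or set those $w$ literals to false. The formula is satisfiable if and only if one of the leaves is.

A path has at most $m$ steps of the first kind. So at most $(m+1)^j$ leaves are reached by exactly $j$ steps of the second kind, and these leaves have $n-jw$ variables. At a leaf, the number of violated clauses is a sum of products with parameters at most $(m,w,1)$. Here $\ell=O(n^{1-\zeta/2}\log^9n)=o(n)$. Testing every leaf for the value $0$ takes time
\[
\sum_{j\le n/w}(m+1)^j\,2^{(1-\eps)(n-jw)+o(n)}=2^{(1-\eps)n+o(n)}.
\]

(ii) Write a constraint as $f(\sigma)$, where $\sigma$ is its number of true literals and $f:\{0,\dots,w\}\to\{0,1\}$. Let $\sum_t\Lambda_{a,t}Y^t$, for $a=1,\dots,w+1$, be the Lagrange polynomials for the nodes $1,\dots,w+1$. Interpolating $Y^\sigma$ shows that $\sum_aa^\sigma\Lambda_{a,t}$ is $1$ if $t=\sigma$ and $0$ otherwise. Hence
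\[
f(\sigma)=\sum_{a=1}^{w+1}\Big(\sum_tf(t)\Lambda_{a,t}\Big)a^\sigma.
\]
The numbers $w!\,\Lambda_{a,t}$ are integers with $O(w\log 2w)$ bits. Also, $a^\sigma$ is the product of $1+(a-1)\lambda$ over the literals $\lambda$ of the constraint. So $w!$ times the number of satisfied constraints is a sum of $m(w+1)$ products, with $\log A=O(w\log 2w)$. Then $\ell=O(w^{5.5}\sqrt m\log n)=o(n)$, and the largest listed value gives the optimum.
\end{proof}

\section{A $2^{(1-\eps)n}$ runtime Algorithm for Polynomial Objectives}\label{sec:algo}

In this section we prove Theorem~\ref{thm:upper}. Write $\ph(t):=\exp(2\pi it)$. For a Laurent polynomial $F$, let $\|F\|_1$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. Throughout, $n$ is sufficiently large in terms of the constants.

\begin{lemma}\label{lem:torus}
For every $\beta>0$ there is a $\gamma>0$ for which the following holds. In time $2^{\beta n}\poly(n)$ one can construct a Laurent polynomial $H(u_1,\dots,u_n)$ with rational coefficients such that:
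\begin{itemize}
\item[(a)] $H$ has at most $2^{\beta n}$ monomials, and $\|H\|_1\le2^{\beta n}$;
\item[(b)] each monomial involves at most $\beta n$ variables, with exponents bounded in terms of $\beta$ alone;
\item[(c)] if $u_1,\dots,u_n$ are independent and uniform on the unit circle, then $|H(u)-u_1\cdots u_n|\le2^{-\gamma n}$ with probability at least $1-2^{-\gamma n}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $0<\eta\le\min(\beta,1/2)$ be a constant to be fixed below, and let $K:=\lceil10^9/\eta^2\rceil$. For $u=e^{it}$ with $t\in(-\pi,\pi]$, let $\theta(u)$ be the $K$-th Fej\'er mean of the function $t$:
\[
\theta(u):=2\sum_{k=1}^K\Big(1-\frac k{K+1}\Big)\frac{(-1)^{k+1}}{k}\sin kt.
\]
The Fej\'er kernel is nonnegative with mean $1$, so $|\theta|\le\pi$. For uniform $u$ we have $\E\theta=0$, and Parseval's identity gives
\[
\E(t-\theta)^2=\frac{2K}{(K+1)^2}+\sum_{k>K}\frac2{k^2}\le\frac4K.
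\]
Since $2i\sin kt=u^k-u^{-k}$, the function $G(u):=i\theta(u)$ is a rational Laurent polynomial, and $\|G\|_1\le2+2\ln K$.

Let $\exp_K(v):=\sum_{j\le K}v^j/j!$. For $|v|\le2\pi$ it is within $1/K$ of $e^v$. Define
\[
\phi(u,z):=\exp_K\big(zG(u)\big)+z\cdot\big(u-\exp_K(G(u))\big).
\]
Then $\phi(u,0)=1$ and $\phi(u,1)=u$. With $D:=\lfloor\eta n\rfloor$, put
\[
F(z):=\prod_{l=1}^n\phi(u_l,z)=\sum_jF_j(u)\,z^j,\qquad H:=\sum_{j\le D}F_j.
\]
Note that $F(1)=u_1\cdots u_n$.

\emph{Size.} Write $\phi=1+\sum_{j=1}^Kz^j\phi_j(u)$. The exponents in each $\phi_j$ lie in $[-K^2,K^2]$, and $\sum_j\|\phi_j\|_1\le2e^{\|G\|_1}\le15K^2$. A term that contributes to $H$ takes the summand $1$ from all but at most $D$ of the $n$ factors. This proves (b). It also bounds both $\|H\|_1$ and the number of candidate monomials by
\[
\sum_{j\le D}\binom nj(15K^2)^j\le\big(15eK^2/\eta\big)^{\eta n}.
\]
As $\eta\log(K^2/\eta)\to0$ when $\eta\to0$, we can fix $\eta$ so that (a) holds. The coefficient of a given monomial is found in polynomial time, by multiplying $n$ polynomials in $z$ and summing the coefficients up to degree $D$.

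\emph{Error.} Let $\chi(u):=2|t-\theta(u)|+3/K$. For $|z|=2$ we have $|\phi(u,z)-e^{zG(u)}|\le\chi(u)$ and $|e^{zG(u)}|=e^{-\theta(u)\operatorname{Im}z}\ge e^{-2\pi}$. Hence $|\phi(u,z)|\le\exp\big(-\theta(u)\operatorname{Im}z+e^{2\pi}\chi(u)\big)$, and so
\[
\max_{|z|=2}|F(z)|\le\exp\Big(2\,\Big|\sum_l\theta(u_l)\Big|+e^{2\pi}\sum_l\chi(u_l)\Big).
\]
Both $\theta$ and $\chi$ are bounded by absolute constants, and $e^{2\pi}\E\chi\le5e^{2\pi}/\sqrt K\le\eta/8$. By Hoeffding's inequality, each of the two terms in the exponent is at most $\eta n/4$, except with probability $2^{-\Omega(\eta^2n)}$. In that case Cauchy's estimate gives $|F_j|\le2^{-j}e^{\eta n/2}$ for all $j$. Therefore
\[
|F(1)-H|\le2^{-D}e^{\eta n/2}\le2\cdot2^{-\eta n/4}.
\]
This proves (c) for a small enough $\gamma$.
\end{proof}

An \emph{expression of size $S$} is a sum of at most $S$ terms $c\cdot\ph(\alpha)\cdot\prod_{l\in I}x_l$, with rational $c$ and real $\alpha$, in which the numbers $|c|$ add up to at most $S$. For now we compute with the phases $\alpha$ exactly. Precision is treated at the end of the section.

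\begin{lemma}\label{lem:phase}
For every $q\ge0$ and $\beta>0$ there is a $\gamma>0$ for which the following holds. Given a real multilinear polynomial $P$ of degree at most $q$ in $n$ variables, one can sample in time $2^{\beta n}\poly(n)$ an expression $\widetilde P$ of size $2^{\beta n}$ such that, for every $x\in\{0,1\}^n$,
\[
\Pr\Big[\big|\widetilde P(x)-\ph(P(x))\big|>2^{-\gamma n}\Big]\le2^{-\gamma n}.
\]
\end{lemma}

\begin{proof}
We use induction on $q$. For $q=0$ a single term is exact. For $q\ge1$, let $\gamma_1$ be the constant for degree $q-1$ and parameter $\beta/2$. Apply Lemma~\ref{lem:torus} with $\beta_0:=\min(\beta,\gamma_1)/8$. This gives a constant $\gamma_0$ and a Laurent polynomial $H=\sum_kc_ku^k$, where $k$ ranges over vectors in $\Z^n$.

Write $P=P(0)+\sum_lx_lP_l$, where each $P_l$ is multilinear of degree at most $q-1$. Draw independent uniform $r_1,\dots,r_n\in[0,1)$ and set $u_l(x):=\ph(r_l+x_lP_l(x))$. For each fixed $x$, the $u_l(x)$ are independent and uniform on the circle, and
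\[
\ph(P(x))=\ph\Big(P(0)-\sum_lr_l\Big)\cdot\prod_lu_l(x).
\]
Replace the last product by $H(u(x))$. If the vector $k$ has support $I$, then on $\{0,1\}^n$ we have
\begin{equation}\label{eq:split}
u(x)^k=\ph(\ip kr)\sum_{J\subseteq I}\ \prod_{l\in J}x_l\prod_{l\in I\setminus J}(1-x_l)\cdot\ph\Big(\sum_{l\in J}k_lP_l(x)\Big).
\end{equation}
The polynomial in the last factor has degree at most $q-1$. For each pair $(k,J)$, replace that factor by an expression of size $2^{\beta n/2}$ sampled by the induction hypothesis. Expand, use $x_l^2=x_l$, and call the result $\widetilde P$.

For one $k$, the products over $J$ and $I\setminus J$ expand into $3^{|I|}$ monomials in total, with coefficients $\pm1$. So $\widetilde P$ has size at most $2^{\beta_0n}\,3^{\beta_0n}\,2^{\beta n/2}\le2^{\beta n}$. The sampling time obeys the same bound up to a polynomial factor.

Now fix $x$. The first replacement causes an error of at most $2^{-\gamma_0n}$, except with probability $2^{-\gamma_0n}$. In~\eqref{eq:split}, only $J=\{l\in I:x_l=1\}$ contributes at $x$. So at most $2^{\beta_0n}$ of the sampled expressions matter. Except with probability $2^{(\beta_0-\gamma_1)n}$, each of them errs by at most $2^{-\gamma_1n}$. Their total error is then at most $\|H\|_1\,2^{-\gamma_1n}\le2^{(\beta_0-\gamma_1)n}$. Hence $\gamma:=\min(\gamma_0,\gamma_1)/2$ works.
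\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that the input polynomial $P$ is multilinear.

\emph{Finding a root.} We first show how to find an $x\in\{0,1\}^n$ with $P(x)=0$, if there is one. Take $\gamma\le1/2$ from Lemma~\ref{lem:phase} with $\beta=1/2$, and let $m:=\lfloor\gamma n/4\rfloor$. Split $x=(y,z)$ with $z\in\{0,1\}^m$. As $P$ takes integer values,
\[
N(y):=\#\{z:P(y,z)=0\}=\E_\lambda\sum_z\ph\big(\lambda P(y,z)\big),
\]
where $\lambda$ is uniform in $[0,1)$. Draw $R:=2^{2m+10}$ independent values $\lambda_1,\dots,\lambda_R$. For each $j$, sample an expression $\widetilde P_j$ for $\lambda_jP$ by Lemma~\ref{lem:phase}, and put
\[
\widetilde N(y):=\frac1R\sum_{j=1}^R\sum_z\widetilde P_j(y,z).
\]

Fix $y$. With exact phases in place of the $\widetilde P_j$, this average has mean $N(y)$ and variance at most $2^{2m}/R=2^{-10}$. By Chebyshev's inequality it is within $1/8$ of $N(y)$ with probability at least $15/16$. Using the $\widetilde P_j$ changes it by at most $2^{m-\gamma n}=o(1)$, except with probability $R\,2^{m-\gamma n}=o(1)$. So $|\widetilde N(y)-N(y)|<1/4$ with probability at least $0.9$.

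Summing a monomial over $z$ gives a monomial in $y$ times a power of two. So the multilinear polynomial $\widetilde N$ can be written down in time $R\,2^{n/2}\poly(n)\le2^{3n/4}\poly(n)$. Yates's algorithm evaluates it at all $y$ in time $2^{n-m}\poly(n)$. Repeat this independently $O(n+\log L)$ times, round each estimate to the nearest integer, and take the majority for each $y$. All the numbers $N(y)$ are then correct, except with probability $2^{-2n}/L$. If some $N(y)$ is positive, we find a root by trying all $z$.

\emph{Precision.} The recursion in Lemma~\ref{lem:phase} has depth $q$. Each level forms combinations of $O(n)$ numbers with bounded integer multipliers. So every phase $\alpha$ is an integer combination of the random shifts and one $\lambda_j$, with multipliers of total size $2^L\poly(n)$. The rational factors have $\poly(n)$ bits, and in $\widetilde N$ their absolute values add up to at most $2^n$. It therefore suffices to read $L+O(n)$ bits of each random real and to evaluate each term to $O(n)$ bits. This changes $\widetilde N$ by $o(1)$ and costs a factor $\poly(n,L)$.

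\emph{From roots to minima.} We use the standard scaling argument (see, e.g.,~\cite{NLZ12}). Let $P$ have $S=O(n^q)$ monomials, with coefficients of absolute value less than $2^L$. Obtain $P^{(j)}$ by replacing each coefficient $a$ by $\lfloor a/2^j\rfloor$, and let $\mu_j$ be its minimum over $\{0,1\}^n$. Then $-S\le\mu_L\le0$. The coefficients of $P^{(j)}-2P^{(j+1)}$ lie in $\{0,1\}$, so
\[
2\mu_{j+1}\le\mu_j\le2\mu_{j+1}+S.
\]
Thus $\mu_L,\mu_{L-1},\dots,\mu_0$ can be found in turn, each by searching for roots of $P^{(j)}-t$ for $S+1$ integers $t$. The last round also returns a minimizer of $P=P^{(0)}$. The total time is $2^{(1-\gamma/4)n}\poly(n,L)$, and the total error probability is at most $2^{-n}$.
\end{proof}

\section{Fine-Grained Complexity of Other Clustering Objectives}\label{sec:cons}

The first corollary extends the 2-means and 2-min-sum algorithms of~\cite{AKP24}, which are the cases $z=2$ and $r=2$, to all higher orders.

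\begin{corollary}
Fix an even $z\ge2$ and an integer $r\ge2$. There is an $\eps>0$ such that each of the following costs can be minimized over all partitions of $n$ items into nonempty clusters $C_1,C_2$, in randomized time $2^{(1-\eps)n}$ times a polynomial in the input length:
\begin{itemize}
\item[(i)] $\sum_j\sum_{p\in C_j}\|p-\mu_j\|^z$, where the items are rational points in $\R^d$ and $\mu_j$ is the centroid of $C_j$;
\item[(ii)] $\sum_j\sum_{I\subseteq C_j,\,|I|=r}D(I)$, where $D$ is any rational dissimilarity function on sets of $r$ items.
\end{itemize}
\end{corollary}

\begin{proof}
Try each value $a\in[n-1]$ of $|C_1|$, and let $x$ be the indicator vector of $C_1$. The centroids are $\frac1a\sum_ix_ip_i$ and $\frac1{n-a}\sum_i(1-x_i)p_i$. So cost (i) is a polynomial in $x$ of degree at most $z+1$. Cost (ii) has degree at most $r$. Clear denominators and add $\Gamma\cdot(\sum_ix_i-a)^2$, where the integer $\Gamma$ exceeds twice the sum of the absolute values of the coefficients. Every minimizer then has $\sum_ix_i=a$. The coefficients have polynomially many bits, so Theorem~\ref{thm:upper} applies.
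\end{proof}

The second corollary gives matching bounds for $k$-center.

\begin{corollary}
For every $k$, Euclidean $k$-center can be solved in time $2^n$ times a polynomial in the input length. For every fixed $k\ge2$, an algorithm with running time $2^{(1-\eps)n}\cdot\poly(n,d,M)$ would imply both conclusions of Theorem~\ref{thm:lower}.
\end{corollary}

\begin{proof}
The upper bound is standard. Whether a subset fits in a ball of the given radius is decided by a convex quadratic program, which is solvable in polynomial time~\cite{KTK79}. Whether $k$ such subsets cover the input is decided by inclusion--exclusion in time $2^n\poly(n)$~\cite{BHK09}.

For the lower bound, add $k-2$ points to a 2-center instance, each at distance more than twice the given radius from all other points. Each new point needs a ball of its own, so the answer is unchanged.
\end{proof}

\end{document}
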